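\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HH}{HH}

\begin{document}

\title{A Classification of Link Homologies by Plane Curves}
\author{Claude}
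\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the link homologies over $\C$ which are defined on the oriented cube of resolutions by a homotopy coherent Markov trace with a K\"unneth formula. They correspond to plane curves $W(x,y)=0$. HOMFLY-PT homology is the case $W=0$, and $sl_N$ homology is the case $W=x^N$. Each theory is the limit of a spectral sequence from HOMFLY-PT homology, and its stable homology of torus knots is the Koszul homology of the equations for jets of sections of the curve.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the place of HOMFLY-PT homology among link homologies. Dunfield, Gukov and Rasmussen \cite{DGR} proposed that it unifies the other known theories, through a list of differentials leading to the $sl_N$ homologies and to knot Floer homology. For polynomials the corresponding list is known to be complete: by Ocneanu's theorem, every Markov trace on the Hecke algebras comes from the HOMFLY-PT polynomial \cite{Jones}. It is natural to ask for the complete list one level up.

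\begin{ques}\label{question}
What are all the link homologies that can be built on the oriented cube of resolutions?
\end{ques}

Earlier work has treated particular theories. Rasmussen \cite{Ras} constructed spectral sequences from HOMFLY-PT homology to $sl_N$ homology. Manolescu \cite{Man} conjectured that the cube spectral sequence for knot Floer homology has HOMFLY-PT homology as its $E_2$ page, and Dowlin \cite{D1} showed that this page is an invariant categorifying the HOMFLY-PT polynomial. Spectral sequences connecting the two theories were later found by Dowlin \cite{D2} and by Beliakova, Putyra, Robert and Wagner \cite{BPRW}. The work closest to ours is that of Oblomkov and Rozansky \cite{OR}. They observed that a polynomial in two variables gives a differential in their Hilbert scheme model of HOMFLY-PT homology, and proved that the monomials $x^my^k$ give link homologies for $gl(m|k)$.

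We answer Question \ref{question} for \emph{Markov traces} (Definition \ref{markov}), a derived and multiplicative version of a notion of Rouquier \cite{Rou}. A Markov trace assigns a $\Z_2$-graded complex to each complex of Soergel bimodules, so it has skein exact triangles, and its cube spectral sequence may have higher differentials. We require homotopy coherent invariance under conjugation, a K\"unneth formula, finite generation for the unknot, and invariance under both stabilizations. The isomorphism for positive stabilization must be a birth followed by a saddle. No quantum grading is assumed.

Let $\cO=\C[x][[y]]$. By Weierstrass preparation, every formal plane curve germ at the origin has an equation in $\cO$.

\begin{thm}\label{main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Each $W\in\cO$ gives a Markov trace $F_W$, and hence a link homology $H_W$. The theory $H_0$ is unreduced HOMFLY-PT homology, and $H_{x^N}$ is $sl_N$ homology.
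\item The traces $F_W$ and $F_{W'}$ are isomorphic if and only if $W$ and $W'$ generate the same ideal.
\item Every Markov trace is either isomorphic to $F_W$ for some $W\ne0$, or stably isomorphic to $F_0$.
\end{enumerate}
\end{thm}

\noindent
Stable isomorphism means isomorphism after adding the same finitely generated projective summand to both sides; see Section \ref{zero}. The axioms make no mention of a curve. It appears because they force the complex of the unknot to be a mapping cone with a single entry, and that entry is $W$.

All of these theories have spectral sequences of the two kinds discussed above.

\begin{thm}\label{ss}
There is a spectral sequence from $H_0(L)$ to $H_W(L)$ whose pages are link invariants. The cube spectral sequence for $H_W(L)$ has $E_2$ page $H_{W(x,0)}(L)$. In particular, this page is HOMFLY-PT homology whenever $y$ divides $W$.
\end{thm}

\begin{cor}\label{graded}
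For $W\neq0$, the trace $F_W$ admits a quantum grading preserved by its differential if and only if $W$ is a unit times a monomial $x^my^k$.
\end{cor}

The geometry of the curve is visible in the homology of torus links. Let $H_W(T(n,\infty))$ be the direct limit of the groups $H_W(T(n,m))$ under the saddle maps. Define polynomials $w_j\in\C[u_0,\dots,u_{n-1}]$ by
\begin{equation}\label{jets}
W(u_0+u_1y+\dots+u_{n-1}y^{n-1},\,y)\equiv\sum_{j=0}^{n-1}w_jy^j \pmod{y^n}.
\end{equation}
Their common zeros are the arcs $x=u(y)$ which lie on the curve modulo $y^n$.

\begin{thm}\label{stable}
The group $H_W(T(n,\infty))$ is the homology of the Koszul complex
\[ \C[u_0,\dots,u_{n-1}]\otimes\Lambda(\xi_0,\dots,\xi_{n-1}),\qquad d\xi_j=w_j. \]
\end{thm}

\noindent
The case $W=0$ is due to Hogancamp \cite{Hog}. For $W=x^2$ this is the complex predicted by Gorsky, Oblomkov and Rasmussen \cite{GOR}, and a deformed version of the case $W=x^N$ was proved in \cite{BGHW}. We use Theorem \ref{stable} to show that the higher terms of $W$ affect the homology groups of links, and not only the traces.

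\begin{cor}\label{infinite}
The curves $x^2=y^{2k+1}$ give infinitely many distinct link invariants, each with Khovanov homology as the $E_2$ page of its cube spectral sequence.
\end{cor}

As anticipated in \cite{OR}, knot Floer homology should correspond to the node $xy=0$. We do not prove that the knot Floer cube extends to a Markov trace, and we do not compare $H_{x^my^k}$ with the groups of \cite{OR}.

Section 2 reviews traces on Soergel bimodules and states the axioms. Section 3 gives a model for traces which is compatible with disjoint union. We construct $F_W$ and prove its invariance in Section 4, and prove the classification in Section 5. Section 6 treats torus links.

\section{Background}

We work over $\C$. Unless stated otherwise, morphisms of dg modules are even morphisms in the derived category, and tensor products over dg algebras are derived.

\subsection{The Oriented Cube of Resolutions}

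Let $R_n=\C[x_1,\dots,x_n]$ and $B_i=R_n\otimes_{R_n^{s_i}}R_n$. Let $\cB_n$ be the category whose objects are words in the $B_i$, regarded as bimodules, and whose morphisms are all bimodule maps. Morphism spaces carry a quantum grading with $\deg_q x_i=2$. We identify words which differ by commuting distant letters. Then concatenation is strictly associative, and disjoint union $\boxtimes:\cB_m\times\cB_n\to\cB_{m+n}$ is strictly monoidal. We write $X^+=X\boxtimes R_1$.

Let $\cK_n$ denote the bounded complexes of finite sums of objects of $\cB_n$. Their differentials need not be homogeneous. The edge maps of the cube are the multiplication $\mu:B_i\to R_n$ and the map $\zeta:R_n\to B_i$ with $\zeta(1)=1\otimes x_{i+1}-x_i\otimes1$. Underlining the term of degree zero, set
\[ T_i=[B_i\xrightarrow{\mu}\underline{R_n}],\qquad T_i^{-1}=[\underline{R_n}\xrightarrow{\zeta}B_i],\qquad Q_i=[R_n\xrightarrow{x_{i+1}-x_i}\underline{R_n}]. \]
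Up to homotopy, $T_i$ and $T_i^{-1}$ are inverse and satisfy the braid relations \cite{Rou}. Thus a braid gives an object of $\cK_n$, its cube of resolutions. Since $\mu\zeta=x_{i+1}-x_i$, there is an exact triangle
\begin{equation}\label{skein}
T_i^{-1}[1]\xrightarrow{(1,\mu)}Q_i\xrightarrow{(\zeta,1)}T_i .
\end{equation}
We call the inclusion $R_n\to T_i$ the \emph{saddle map}. It factors through $Q_i$.

\subsection{Traces}

Gorsky, Hogancamp and Wedrich \cite{GHW} define a dg category $\Tr(\cB_n)$, the derived horizontal trace, by adjoining homotopy coherent isomorphisms $XY\simeq YX$. The complex of morphisms from $R_n$ to $X$ in this category, which we denote $E(X)$, is the normalized Hochschild complex of $\cB_n$ with coefficients in
\[ (Y,Y')\longmapsto\Hom(Y,XY'). \]
The shuffle product makes $\cA_n=E(R_n)$ a dg algebra in degrees $\le0$, and $E(X)$ a right $\cA_n$-module. Disjoint union gives maps of dg algebras $\cA_m\otimes\cA_n\to\cA_{m+n}$. Put
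\[ \Omega_n=R_n\otimes\Lambda(\theta_1,\dots,\theta_n),\qquad A_n=\Omega_n\rtimes S_n, \]
where $\theta_i$ has degree $-1$ and quantum degree $2$. Sending $\theta_i$ to the Hochschild cycle $1\otimes x_i$ of $R_n=\End(R_n)$ defines a map of dg algebras $\Omega_n\to\cA_n$. We will use the following results.

\begin{thm}[\cite{GHW,GW}]\label{known}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The map $\Omega_n\to\cA_n$ extends to an isomorphism $A_n\cong H(\cA_n)$ which takes $s_i$ to $[\mathrm{id}_{T_i}]=1-[\mathrm{id}_{B_i}]$.
\item The category $H^0\Tr(\cB_n)$ is the ordinary horizontal trace $\Tr_0(\cB_n)$. Each of its objects is a summand of a finite sum of quantum shifts of $R_n$.
\item For $X,Y\in\cK_n$, the modules $E(XY)$ and $E(YX)$ are isomorphic.
\end{enumerate}
\end{thm}

By (b), the module $E(Y)$ is a summand of a finite free module for each $Y\in\cB_n$. It also follows that a dg functor from $\Tr(\cB_n)$ to complexes is, up to quasi-isomorphism, the same thing as an $\cA_n$-module, namely its value on $R_n$.

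\begin{defn}
A \emph{trace} on $n$ strands is a $\Z_2$-graded left dg module $N$ over $\cA_n$. Its value on $X\in\cK_n$ is $F(X)=E(X)\otimes_{\cA_n}N$. We write $HF(X)$ for the homology of $F(X)$.
\end{defn}

An \emph{ordinary trace} is a linear functor $f$ from $\Tr_0(\cB_n)$ to vector spaces. Equivalently, it is a functor on $\cB_n$ with coherent natural isomorphisms $f(XY)\cong f(YX)$. By (b),
\begin{equation}\label{ordinary}
f(Y)=H^0E(Y)\otimes_{R_n\rtimes S_n}f(R_n).
\end{equation}
If we regard $f(R_n)$ as an $\cA_n$-module through $\cA_n\to H^0(\cA_n)$, the resulting trace is $f$ applied termwise. Obtaining link homologies in this way is the annular evaluation of Queffelec, Rose and Sartori. In particular, the modules $(\C[x]/x^N)^{\otimes n}$ give $sl_N$ homology \cite{QRS,GW}.

\begin{lem}\label{kunneth}
For $X\in\cK_m$ and $Y\in\cK_n$, the natural map
\[ (E(X)\otimes E(Y))\otimes_{\cA_m\otimes\cA_n}\cA_{m+n}\longrightarrow E(X\boxtimes Y) \]
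is a quasi-isomorphism.
\end{lem}

\begin{proof}
We may assume that $X\in\cB_m$ and $Y\in\cB_n$. Both sides are then summands of finite free modules, so it is enough to check the claim on $H^0$. There the map is a natural transformation of functors on $\Tr_0(\cB_m)\times\Tr_0(\cB_n)$. It is an isomorphism at $(R_m,R_n)$, and hence everywhere by Theorem \ref{known}(b).
\end{proof}

\subsection{Markov Traces}

By Lemma \ref{kunneth}, an isomorphism $N_{m+n}\cong N_m\otimes N_n$ over $\cA_m\otimes\cA_n$ gives a natural K\"unneth isomorphism $F(X\boxtimes Y)\cong F(X)\otimes F(Y)$.

\begin{defn}\label{markov}
A \emph{Markov trace} consists of traces $N_n$ for $n\ge1$, with $H(N_1)$ finitely generated over $\C[x]$, isomorphisms $N_{m+n}\cong N_m\otimes N_n$ over $\cA_m\otimes\cA_n$, and a morphism of $\cA_1$-modules $\iota:\C[x]\to N_1$, called the \emph{birth map}. For every $X\in\cK_n$ we require the following.
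\begin{enumerate}
\item[(M$+$)] The composition of birth and saddle,
\[ F(X)\xrightarrow{\,v\mapsto v\otimes\iota(1)\,}F(X)\otimes N_1\cong F(X^+)\longrightarrow F(X^+T_n), \]
is an isomorphism on homology.
\item[(M$-$)] The $\Z_2$-graded vector spaces $HF(X^+T_n^{-1})$ and $HF(X)$ are isomorphic.
\end{enumerate}
Two Markov traces are \emph{isomorphic} if their modules $N_n$ are isomorphic for every $n$.
\end{defn}

By Theorem \ref{known}(c) and Markov's theorem, $HF(\beta)$ depends only on the closure of the braid $\beta$.

\subsection{HOMFLY-PT Homology}

Hochschild homology of bimodules, $\HH(Y)=\HH_*(R_n;Y)$, is an ordinary trace. Applying it termwise to the cube gives unreduced HOMFLY-PT homology \cite{Kh}. Its module is $\HH(R_n)=R_n\otimes\Lambda(dx_1,\dots,dx_n)$. As a complex of bimodules, $T_i$ is quasi-isomorphic to the graph of $s_i$ in degree $-1$. Therefore $S_n$ acts on $\HH(R_n)$ by permutations twisted by the sign character.

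The K\"unneth map for $\HH$ commutes with the cyclic symmetries. By (\ref{ordinary}), it is therefore the map obtained from Lemma \ref{kunneth} and $\HH(R_{m+n})=\HH(R_m)\otimes\HH(R_n)$. With $z=x_{n+1}$, it gives
\[ \HH(X^+)=\HH(X)[z]\oplus\HH(X)[z]\,dz. \]
The next lemma is the usual computation behind Markov invariance \cite{KR,Rou}.

\begin{lem}\label{hh}
For $X\in\cB_n$, the map $\mu_*:\HH(X^+B_n)\to\HH(X^+)$ is injective. Its image projects onto $\HH(X)[z]$, and meets $\HH(X)[z]\,dz$ in $(z-x_n)\HH(X)[z]\,dz$.
\end{lem}

\begin{proof}
Let $Y$ be $B_n$ or $R_{n+1}$, and let $z'$ denote the right action of $z$. Then $\HH(X^+Y)$ is the homology of the derived tensor product, over $R_n\otimes R_n$, of $X$ with $\Cone(z-z':Y\to Y)$. We have
\[ B_n=R_n[z,z']/\big((z'-z)(z'-x_n)\big). \]
So in both cases the kernel and cokernel of $z-z'$ are copies of $R_n[z]$. For $B_n$ the kernel is generated by $z'-x_n$. Thus $\mu$ is the identity on cokernels and multiplication by $z-x_n$ on kernels. We get long exact sequences
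\[ \cdots\to\HH(X)[z]\,dz\to\HH(X^+Y)\to\HH(X)[z]\xrightarrow{\ \delta_Y\ }\HH(X)[z]\,dz\to\cdots \]
with $\delta_{R_{n+1}}=0$. Naturality gives $(z-x_n)\delta_{B_n}=0$, so $\delta_{B_n}=0$. The lemma follows by comparing the two short exact sequences.
\end{proof}

\section{A Model for Traces}

To build traces out of tensor powers, we need to replace $\cA_n$ by $A_n$. The formality of $\cA_n$ was conjectured in \cite{GHW} and proved geometrically by Ho and Li \cite{HL}. We need a version which is compatible with disjoint union, and we obtain it by averaging. The first lemma is standard (compare \cite{Bal}).

\begin{lem}\label{naive}
Let a finite group $G$ act on a dg algebra $\Lambda$. Then $D(\Lambda\rtimes G)$ is equivalent to the category of $G$-equivariant objects of $D(\Lambda)$.
\end{lem}

\begin{proof}
Morphisms over $\Lambda\rtimes G$ are the $G$-invariant morphisms over $\Lambda$, so the forgetful functor to equivariant objects is fully faithful. By averaging, an equivariant object is a retract of the module induced from it. The corresponding idempotent lifts to $D(\Lambda\rtimes G)$, where it splits.
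\end{proof}

\begin{prop}\label{model}
There are bigraded dg $(\cA_n,A_n)$-bimodules $P_n$ whose homology is the regular bimodule $A_n$, and morphisms $P_m\otimes P_n\to P_{m+n}$ of $(\cA_m\otimes\cA_n,A_m\otimes A_n)$-bimodules which take $1$ to $1$ on homology.
\end{prop}

\begin{proof}
We work in the derived category of bigraded $(\cA_n,\Omega_n)$-bimodules, on which $S_n$ acts through $\Omega_n$. Let $P$ be the bimodule $\cA_n$. Let $\Gamma$ be the group of pairs $(g,\phi)$, where $g\in S_n$ and $\phi$ is an isomorphism between $P$ and its twist by $g$ which induces right multiplication by $g$ on homology.

We first show that $\Gamma\to S_n$ is onto. Adjoining the complexes $T_i$ to $\cB_n$ changes $\cA_n$ by a quasi-isomorphism of dg algebras, so we may suppose that $\cA_n$ contains the Hochschild complex $C$ of the dg algebra $\End(T_i)$. Left and right multiplication make $\End(T_i)$ an algebra over $R_n\otimes R_n$, and make $C$ a sub-bimodule of $\cA_n$ over $\Omega_n$. Since $T_i$ is invertible, the homology of $\End(T_i)$ is $R_n$ in degree zero, and the two actions on it differ by $s_i$. Truncation connects $\End(T_i)$ to its homology through $R_n\otimes R_n$-algebras. Hence $C$ is isomorphic to the bimodule $\Omega_n$ twisted by $s_i$, with generator $\mathrm{id}_{T_i}$. By Theorem \ref{known}(a), the multiplication map $\cA_n\otimes_{\Omega_n}C\to\cA_n$ gives an element of $\Gamma$ over $s_i$.

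Next, $\End(P)=\Hom_{\Omega_n\otimes\Omega_n}(\Omega_n,\cA_n)$ is finite-dimensional. Indeed, the Koszul resolution of the diagonal bimodule $\Omega_n$ has finitely many generators in each degree $\le0$, while $H(\cA_n)$ vanishes in degrees below $-n$ and is finite-dimensional in each bidegree. Let $J\subset\End(P)$ be the ideal of maps which vanish on homology. All elements of $1+J$ are invertible, so $J$ is nilpotent.

The kernel of $\Gamma\to S_n$ is $1+J$. It has a finite filtration by the normal subgroups $1+J^k$, whose quotients are complex vector spaces. Finite groups have no $H^1$ or $H^2$ with such coefficients. So over each subgroup of $S_n$ the extension has a splitting, unique up to conjugation by $1+J$. A splitting over $S_n$ makes $P$ an equivariant object, and Lemma \ref{naive} turns it into the bimodule $P_n$.

Finally, $P_{m+n}$ and $\cA_{m+n}\otimes_{\cA_m\otimes\cA_n}(P_m\otimes P_n)$ give two splittings over $S_m\times S_n$. They are conjugate, so the two $(\cA_{m+n},A_m\otimes A_n)$-bimodules are isomorphic by a map which is the identity on homology. Its adjoint is the required morphism.
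\end{proof}

The bimodule $P_n$ is free of rank one on either side, so it gives an equivalence $D(\cA_n)\simeq D(A_n)$ preserving homology. The morphisms in the proposition show that these equivalences commute with induction and restriction along $\boxtimes$. From now on we regard traces as $A_n$-modules, and we write $E(X)$ for $E(X)\otimes_{\cA_n}P_n$. Ordinary traces become modules over $A_n/(\theta)=R_n\rtimes S_n$, since a $\Z$-graded module with homology in a single degree is determined by that homology.

The variable $y$ is Koszul dual to $\theta$, as in \cite{GHW,HL}. Let
\[ K=\Omega_1[\gamma],\qquad y=\partial/\partial\gamma,\qquad d=\theta y, \]
where $\gamma$ has degree $-2$ and quantum degree $2$. This is a semifree resolution of the $\Omega_1$-module $\C[x]$. The ring $\cO_n=R_n[[y_1,\dots,y_n]]$ acts on $K^{\otimes n}$, and the map
\begin{equation}\label{koszul}
\cO_n\longrightarrow\End_{\Omega_n}(K^{\otimes n})
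\end{equation}
to the $\Z_2$-graded endomorphism complex is a quasi-isomorphism. To see this, compose with the augmentation: the complex of maps $K^{\otimes n}\to R_n$ is $\cO_n$ with zero differential.

\section{The Proof of Invariance}

\begin{defn}
For $W\in\cO$, let $M_W$ be the cone of $W:K\to K$. Explicitly,
\[ M_W=K\epsilon\oplus K\eta,\qquad d\epsilon=W\eta, \]
with $\epsilon$ odd and $\eta$ even. The trace $F_W$ is given by the $A_n$-modules $M_W^{\otimes n}$, on which $S_n$ permutes the factors with Koszul signs. The K\"unneth isomorphisms are the identity maps, and $\iota$ is the inclusion of $K\eta$.
\end{defn}

Suppressing $\eta$ and writing $W_i=W(x_i,y_i)$, we have
\begin{equation}\label{power}
M_W^{\otimes n}=K^{\otimes n}\otimes\Lambda(\epsilon_1,\dots,\epsilon_n),\qquad d=\sum_i\theta_iy_i+\sum_iW_i\frac{\partial}{\partial\epsilon_i}.
\end{equation}
The number of $\epsilon_i$'s defines a finite filtration, the \emph{$\epsilon$-filtration}, with associated graded module $M_0^{\otimes n}$.

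\begin{proof}[Proof of Theorem \ref{main}(a)]
Since $M_{x^N}\simeq\C[x]/x^N$, the theory $H_{x^N}$ is $sl_N$ homology. The substitution $\epsilon\mapsto1$, $\eta\mapsto dx$ reverses parity, so it identifies the homology of $M_0^{\otimes n}$ with the differential forms twisted by the sign character. This is the module $\HH(R_n)$. Hence $F_0$ is termwise Hochschild homology, and $H_0$ is HOMFLY-PT homology.

For general $W$, the homology of $M_W$ is that of the cone of $W(x,0)$ on $\C[x]$, so it is finitely generated. It remains to check (M$+$) and (M$-$). Let $b:F_W(X)\to F_W(X^+T_n)$ be the map in (M$+$). For (M$-$), use the first map in (\ref{skein}) and the projection $M_W\to K\epsilon$ to define
\begin{align*}
p:F_W(X^+T_n^{-1})[1]\longrightarrow F_W(X^+Q_n)&\simeq\Cone\big(z-x_n\text{ on }F_W(X)\otimes M_W\big)\\
&\longrightarrow\Cone\big(z-x_n\text{ on }F_W(X)\otimes K\epsilon\big)\simeq F_W(X)[1].
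\end{align*}
Here $x_n$ acts on $X$, and $z$ acts as $x$ on the second factor.

The K\"unneth isomorphism is obtained by tensoring $M_W^{\otimes(n+1)}$ with a zigzag of right modules which is natural in $X$ and independent of $W$. So $b$ and $p$ are natural in $X$ and respect the $\epsilon$-filtrations, with a shift by one for $p$. Their associated graded maps are the maps $b$ and $p$ for $W=0$. To prove that they are quasi-isomorphisms, we may therefore assume that $W=0$. Filtering $X$ by degree, we may also assume that $X\in\cB_n$.

Now apply Lemma \ref{hh}. The homology of $F_0(X^+T_n)$ is the cokernel of $\mu_*$, which is $\HH(X)\,dz$, and $b$ is the map $v\mapsto v\,dz$. Thus $b$ is an isomorphism. Since $\mu_*\zeta_*=z-x_n$, the map $\zeta_*$ is injective. The homology of the source of $p$ is then
\[ \operatorname{coker}\zeta_*\cong\operatorname{im}\mu_*\big/(z-x_n)\HH(X^+)\ \subset\ \HH(X)\oplus\HH(X)\,dz. \]
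By the lemma, this subspace is a complement to $\HH(X)\,dz$. The map $p$ projects it to $\HH(X)$, so $p$ is an isomorphism as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
The $\epsilon$-filtration gives a spectral sequence from $H_0(L)$ to $H_W(L)$. Braid relations and conjugation do not change the isomorphism type of $E(\beta)$, and $b$ and $p$ are isomorphisms on the first page. So all pages are invariants.

For the cube filtration, the homology at a vertex $Y$ is
\[ H^0E(Y)\otimes_{R_n\rtimes S_n}H(M_W)^{\otimes n}, \]
because $E(Y)$ is a summand of a free module. The module $M_{W(x,0)}$ is quasi-isomorphic to the $\C[x]$-module $H(M_W)$ with $\theta$ acting by zero. Hence $(E_1,d_1)$ is the complex of the ordinary trace $F_{W(x,0)}$.
\end{proof}

\section{The Proof of the Classification}

By (\ref{koszul}), the $\cO$-module of even morphisms $K\to M_W$ is $\cO/(W)$, so $M_W$ determines the ideal $(W)$. Multiplying $W$ by a unit gives an isomorphic dg module. This proves Theorem \ref{main}(b).

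For part (c), fix a Markov trace $F$ with modules $N_n$. We first find the curve from the diagrams with at most one crossing. We then show that it determines every $N_n$.

\subsection{Finding the Curve}

For $a\in\C$, let $X_a=\Cone(x-a:R_1\to R_1)$. Then $V_a=HF(X_a)$ is the homology of the cone of $x-a$ on $N_1$, and is finite-dimensional. Let $\iota_a\in V_a$ be the image of $\iota(1)$.

A change of basis in the Koszul complex gives an isomorphism $X_a^+Q_1\cong X_a\boxtimes X_a$ which is the identity on $X_a^+$. Thus $HF(X_a^+Q_1)=V_a\otimes V_a$, and the isomorphism in (M$+$) factors as
\begin{equation}\label{factor}
V_a\xrightarrow{\,v\mapsto v\otimes\iota_a\,}V_a\otimes V_a\longrightarrow HF(X_a^+T_1).
\end{equation}

\begin{lem}\label{one}
For some $W\in\cO$ there is an isomorphism $N_1\cong M_W$ which preserves $\iota$.
\end{lem}

\begin{proof}
By (M$\pm$), the triangle (\ref{skein}) gives an exact triangle
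\[ V_a[1]\longrightarrow V_a\otimes V_a\longrightarrow V_a. \]
Taking Euler characteristics gives $\chi(V_a)^2=0$, and taking dimensions gives $(\dim V_a)^2\le2\dim V_a$. So either $V_a=0$, or $V_a$ has one even and one odd dimension. In the second case $\iota_a\neq0$ by (\ref{factor}).

Let $C$ be the cone of $\iota:K\to N_1$. In both cases, the cone of $x-a$ on $C$ has one-dimensional homology in odd degree. This holds for all $a$, and $H(C)$ is finitely generated. Hence $H(C)$ is a free $\C[x]$-module on one odd generator. A cycle representing this generator extends to a map $K[1]\to C$, one power of $\gamma$ at a time, since the obstructions lie in the even part of $H(C)$. This map is a quasi-isomorphism. It follows that $N_1$ is the cone of an even endomorphism of $K$, which is an element of $\cO$ by (\ref{koszul}).
\end{proof}

The K\"unneth isomorphisms now give an isomorphism of $\Omega_n$-modules
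\[ \Phi_0:M_W^{\otimes n}\longrightarrow N_n. \]
By Lemma \ref{naive}, it remains to compare the two actions of $S_n$ in $D(\Omega_n)$.

\subsection{The Case $W\ne0$}

The initial forms of $W_1,\dots,W_n$ for the $y$-adic filtration are nonzero polynomials in disjoint sets of variables. So their Koszul complex over $\cO_n$ is a resolution of
\[ \overline{\cO}_n=\cO_n/(W_1,\dots,W_n). \]
By (\ref{koszul}) and (\ref{power}), the endomorphisms of $M_W^{\otimes n}$ in $D(\Omega_n)$, of either parity, form the exterior algebra over $\overline{\cO}_n$ on the operators $\partial/\partial\epsilon_i$. Similarly,
\[ L_n=\Hom_{D(\Omega_n)}(K^{\otimes n},N_n) \]
is free of rank one over $\overline{\cO}_n$, with generator $\ell=\Phi_0\iota^{\otimes n}$. It carries a semilinear action of $S_n$.

Let $Z\subset\C$ be the zero set of $W(x,0)$, which is finite or all of $\C$. The maximal ideals of $\overline{\cO}_n$ are the points $(x,y)=(\mathbf a,0)$ with $\mathbf a\in Z^n$. Write $L_n(\mathbf a)$ for the fibre of $L_n$ at such a point. The operators $\partial/\partial\epsilon_i$ generate a nilpotent ideal and kill $\iota^{\otimes n}$. So a morphism $\Phi:M_W^{\otimes n}\to N_n$ is an isomorphism if and only if $\Phi\iota^{\otimes n}$ is nonzero in every fibre.

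\begin{lem}\label{sign}
The stabilizer of $\mathbf a\in Z^n$ acts trivially on the line $L_n(\mathbf a)$.
\end{lem}

\begin{proof}
The stabilizer is generated by transpositions. After conjugating, it suffices to treat $s_1$ when $a_1=a_2=a$. For $n>2$, the K\"unneth isomorphism gives an $S_2$-equivariant map $L_2\otimes L_{n-2}\to L_n$ which is an isomorphism on fibres. So we may assume that $n=2$.

Suppose that $s_1$ acts by $-1$ on $L_2(a,a)$. Then $f=(\ell-s_1\ell)/2$ agrees with $\ell$ in this fibre. Since $f$ is anti-invariant, it is a morphism of traces $R_2\otimes\mathrm{sgn}\to N_2$. Its source is the ordinary trace $\HH_0$.

On $X_a^+Q_1\cong X_a\boxtimes X_a$ the trace $\HH_0$ has homology $\C$, on which $\cO_2$ acts by evaluation at $(a,a,0,0)$. Hence $f$ takes the generator to $\iota_a\otimes\iota_a$. On $X_a^+T_1$ the trace $\HH_0$ is acyclic, because $\mu$ is an isomorphism on $\HH_0$. By naturality, the second map in (\ref{factor}) kills $\iota_a\otimes\iota_a$. But $a\in Z$, so $\iota_a\ne0$, and this contradicts (M$+$).
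\end{proof}

For $r\in R_n$, the morphism $\Phi=\sum_{g\in S_n}g(\Phi_0r)g^{-1}$ is equivariant, and
\[ \Phi\iota^{\otimes n}=\sum_g g(r\ell). \]
If $Z$ is finite, choose $r$ equal to $1$ at one point of each orbit in $Z^n$, and to $0$ at the other points of $Z^n$. By Lemma \ref{sign} the sum is nonzero at the chosen points. It is invariant, so it is nonzero in every fibre.

If $Z=\C$, take $r=1$ and write $g\ell=c_g\ell$. The polynomial $c_g(x,0)$ has no zeros, so it is constant. Lemma \ref{sign} at $\mathbf a=0$ shows that the constant is $1$. Again the sum is nonzero in every fibre.

In both cases $\Phi$ is an equivariant isomorphism. By Lemma \ref{naive}, $N_n\cong M_W^{\otimes n}$ over $A_n$, so $F$ is isomorphic to $F_W$.

\subsection{The Case $W=0$}\label{zero}

We will show that each $N_n$ is isomorphic to a finitely generated projective $\Z_2$-graded module over $R_n\rtimes S_n$, with zero differential, and that
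\[ N_n\oplus N'\cong M_0^{\otimes n}\oplus N' \]
for another such module $N'$. This is what we mean by \emph{stably isomorphic}.

Over $\Omega_n$, the module $N_n$ is a finite sum of copies of $K^{\otimes n}$ and $K^{\otimes n}[1]$. By (\ref{koszul}) and Lemma \ref{naive}, we have $N_n\cong K^{\otimes n}\otimes_{\cO_n}L$, where $L$ is a $\Z_2$-graded equivariant $\cO_n$-module which is free of finite rank. Such a module is projective over $\cO_n\rtimes S_n$. The $y_i$ lie in the Jacobson radical, so $L\cong\cO_n\otimes_{R_n}L/(y)$. Therefore $N_n\cong L/(y)$, which proves the first claim.

The ring $R_n\rtimes S_n$ is graded, Noetherian and of finite global dimension. Hence the class of a finitely generated projective module in $K_0$ is determined by its fibre at $x=0$, as a representation of $S_n$ \cite[\S6, Theorem 7]{Qui}. Let $\rho_0$ and $\rho_1$ be the differences between the fibres of $N_n$ and $M_0^{\otimes n}$ in even and odd degree. We show by induction on $n$ that they vanish. The case $n=1$ is Lemma \ref{one}.

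By induction and the K\"unneth isomorphisms, $\rho_i$ restricts to zero on each $S_m\times S_{n-m}$ with $0<m<n$. Its character is then supported on the $n$-cycles. So if $U$ is the reflection representation,
\[ \rho_i=c_i\sum_{k=0}^{n-1}(-1)^k[\Lambda^kU]\qquad\text{for some }c_i\in\Z. \]
Let $X\in\cK_n$ be obtained from $X_0$ by $n-1$ positive stabilizations. By (M$+$), both $F(X)$ and $F_0(X)$ have homology with one even and one odd dimension. The module $M_0^{\otimes n}$ is the sum of one even and one odd copy of each $R_n\otimes\Lambda^kU$. So exactly one of the traces $R_n\otimes\Lambda^kU$ has nonzero homology on $X$, and that homology is a line.

The even and odd dimensions of the homology on $X$ are additive on $K_0$. They are finite for every projective module, since each $x_i$ acts null-homotopically on $X$. Their differences for $F$ and $F_0$ are therefore $\pm c_0$ and $\pm c_1$, in some order. Hence $c_0=c_1=0$. This completes the proof of Theorem \ref{main}.

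\subsection{Gradings}

\begin{proof}[Proof of Corollary \ref{graded}]
The variables $x$ and $y$ have quantum degrees $2$ and $-2$. If $W=x^my^k$, then giving $\epsilon$ quantum degree $2m-2k$ grades all the modules $M_W^{\otimes n}$.

Conversely, suppose that $M_W$ is isomorphic to a module with a quantum grading. Then it is isomorphic to its twist by $(x,\theta)\mapsto(\lambda x,\lambda\theta)$ for every $\lambda\in\C^*$. Since $M_W$ determines $(W)$, this ideal is invariant under $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$. By Weierstrass preparation it has a unique generator of the form
\[ y^k\big(x^m+f_1(y)x^{m-1}+\dots+f_m(y)\big),\qquad f_j\in\C[[y]]. \]
Uniqueness gives $f_j(\lambda^{-1}y)=\lambda^jf_j(y)$ for all $\lambda$, so every $f_j$ is zero.
\end{proof}

\section{Relationship with Jets}

Let $c=T_1\cdots T_{n-1}$, so that $c^m$ is the cube of $T(n,m)$. The saddle maps give an inclusion $R_n\to c$, and hence inclusions $c^m=c^mR_n\to c^{m+1}$. Let $D$ be the direct limit of the bigraded right $A_n$-modules $E(c^m)$. Then
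\[ H_W(T(n,\infty))=H(D\otimes_{A_n}M_W^{\otimes n}). \]

We will identify $D$ by a universal property. Let $e\in\C[S_n]$ be the symmetrizer, and let $\cL$ be the localizing subcategory of bigraded right $A_n$-modules generated by the shifts of $(1-e)A_n$. Its right orthogonal $\cL^\perp$ consists of the modules on whose homology $S_n$ acts trivially. Up to isomorphism there is at most one map from $A_n$ to an object of $\cL^\perp$ whose cone lies in $\cL$, since any two such maps factor uniquely through each other. We write $\C$ for the $A_n$-module on which the $x_i$ and $\theta_i$ act by zero and $S_n$ acts trivially.

\begin{lem}\label{local}
The module $D$ lies in $\cL^\perp$, and the cone of $A_n=E(c^0)\to D$ lies in $\cL$.
\end{lem}

\begin{proof}
The saddle map $B_j\to T_jB_j$ is null-homotopic, because $\mu\otimes1:B_jB_j\to B_j$ is split surjective. The map $R_n\to c$ factors through each $T_j$. So for any nonempty word $Y'$, the maps $c^mY'\to c^{m+1}Y'$ are null-homotopic, and $\varinjlim\Hom(Y,c^mY')$ is acyclic for all $Y$. It follows that the Hochschild chains involving only nonempty words form an acyclic subcomplex of $\varinjlim E(c^m)$. Right multiplication by $[\mathrm{id}_{B_i}]=1-s_i$ factors through this subcomplex. Hence $D\in\cL^\perp$.

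The cone has an exhaustive filtration whose quotients are shifts of modules $E(Y)$, with $Y$ a nonempty word. The bimodule $R_n$ is not a summand of any such word. So there is a monoidal functor from $\cB_n$ to vector spaces which takes $R_n$ to $\C$, and takes nonempty words and the $x_i$ to zero. This is an ordinary trace with module $\C$. By (\ref{ordinary}), the graded projective module $E(Y)$ has no summand which is a shift of $eA_n$, so it lies in $\cL$.
\end{proof}

We now build a second module with these properties. Let $\cH\subset\C[t_1,\dots,t_n]$ be the space of harmonic polynomials, that is, those killed by all symmetric polynomials without constant term in the operators $\partial_i=\partial/\partial t_i$. It is the dual of the coinvariant algebra of $\C[\partial_1,\dots,\partial_n]$. In particular, $\partial_i^n=0$ on $\cH$. Write $u(y)=\sum_{j<n}u_jy^j$, and set
\[ G=\cH[u_0,\dots,u_{n-1}]\otimes\Lambda(\theta_1,\dots,\theta_n),\qquad d=-\sum_i\theta_i\partial_i. \]
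This is a right $A_n$-module, on which $x_i$ acts by $u(\partial_i)$, $\theta_i$ acts by multiplication, and $S_n$ permutes the $t_i$ and the $\theta_i$. It is bigraded if $t_i$ has degree $-2$ and quantum degree $2$, and $u_j$ has degree $-2j$ and quantum degree $2j+2$. The cycle $1$ defines a map $A_n\to G$.

\begin{lem}\label{compute}
For every $W$, the complex $G\otimes_{A_n}M_W^{\otimes n}$ is quasi-isomorphic to the Koszul complex of Theorem \ref{stable}, with $1\otimes\eta^{\otimes n}$ corresponding to $1$.
\end{lem}

\begin{proof}
The complex $G\otimes_{\Omega_n}K^{\otimes n}$ is $\cH[u]\otimes\Lambda(\theta)\otimes\C[\gamma]$, with differential $\sum_i\theta_i(\partial/\partial\gamma_i-\partial_i)$. Conjugation by $\exp(\sum\gamma_i\partial_i)$ turns this into the de Rham differential in the $\gamma_i$. So $f(t)\mapsto f(t+\gamma)$ is an equivariant quasi-isomorphism from $\cH[u]$ to this complex. It is $\cO_n$-linear if $x_i$ and $y_i$ act on $\cH[u]$ by $u(\partial_i)$ and $\partial_i$. By (\ref{power}) and (\ref{jets}), our complex is therefore quasi-isomorphic to
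\[ \C[u]\otimes(\cH\otimes\Lambda(\epsilon))^{S_n},\qquad d=\sum_iW(u(\partial_i),\partial_i)\frac{\partial}{\partial\epsilon_i}=\sum_{j<n}w_j\omega_j, \]
where $\omega_j=\sum_i\partial_i^j\,\partial/\partial\epsilon_i$.

By Solomon's theorem \cite{Sol}, the $S_n$-invariants in the tensor product of the coinvariant algebra with $\Lambda(\partial/\partial\epsilon_1,\dots,\partial/\partial\epsilon_n)$ form the exterior algebra on $\omega_0,\dots,\omega_{n-1}$. The space $(\cH\otimes\Lambda(\epsilon))^{S_n}$ is the dual module. It is thus $\Lambda(\xi_0,\dots,\xi_{n-1})$, with $\omega_j=\partial/\partial\xi_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
By the two lemmas, it suffices to show that $G\in\cL^\perp$ and that the cone $C$ of $A_n\to G$ lies in $\cL$.

The homology of $G$ is $\C[u]\otimes\operatorname{Ext}_{\C[\partial]}(\C,\cH)$. The elementary symmetric polynomials form a regular sequence, so $\cH$ has an equivariant injective resolution by sums of copies of $\C[t]$, with $S_n$ acting only on the $t_i$. Hence $S_n$ acts trivially on $H(G)$.

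For $W=x$ we have $M_x^{\otimes n}\simeq\C$ and $w_j=u_j$. Lemma \ref{compute} then shows that $C\otimes_{A_n}\C=0$. The module $C$ lies in nonnegative quantum degrees, and the part of $A_n$ in quantum degree zero is the semisimple algebra $\C[S_n]$. So $C$ has a minimal resolution, built by induction on quantum degree from shifts of summands of $A_n$. The copies of $eA_n$ in this resolution are counted by $C\otimes_{A_n}\C$. There are none, so $C\in\cL$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
Let $W=x^2-y^{2k+1}$. By Theorem \ref{ss}, the cube spectral sequence has Khovanov homology $H_{x^2}$ as its $E_2$ page. The module $M_W$ is graded modulo $4k+2$, and the homology at each vertex of the cube lies in degree zero. So $d_r=0$ unless $r\equiv1\pmod{4k+2}$. For a fixed link $L$, it follows that $\dim H_W(L)=\dim H_{x^2}(L)$ once $k$ is large.

Now fix $k$ and take $n=2k+2$. The congruence $u(y)^2\equiv y^{2k+1}\pmod{y^n}$ has no solutions, so the $w_j$ generate the unit ideal and $H_W(T(n,\infty))=0$. Thus the class $\eta^{\otimes n}$ of the oriented resolution vanishes in $H_W(T(n,m))$ for some $m$. By Lemma \ref{compute} for the curve $x^2=0$, the same class is nonzero in $H_{x^2}(T(n,m))$. It lies in the smallest subcomplex of the cube filtration, so it is the target of a higher differential. Hence
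\[ \dim H_W(T(n,m))<\dim H_{x^2}(T(n,m)). \]
Each value of $k$ therefore gives an invariant different from those of all sufficiently large $k$.
\end{proof}

\begin{rem}
For the node $W=xy$ we have $w_0=0$ and $w_j=u_{j-1}$ for $j\geq1$. The stable homology is then two copies of $\C[u_{n-1}]$, with $u_{n-1}$ in quantum degree $2n$. This matches the limit $1/(1-t^n)$ of $\Delta_{T(n,m)}(t)/(1-t)$, as one would expect from unreduced knot Floer homology.
\end{rem}

\end{document}
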